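\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Knull}{\operatorname{K}_0}
\newcommand{\Var}{\mathit{Var}}
\newcommand{\VF}{\mathit{VF}}
\newcommand{\KU}{\mathit{KU}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\tube}[2]{\mathopen{]}#1\mathclose{[}_{#2}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
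\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\begin{document}
\title[Motivic zeta functions of Fano threefolds and hypersurfaces]
{On the rationality of motivic zeta functions of Fano threefolds and hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Kapranov's zeta function over the Grothendieck ring of complex
varieties with the affine line inverted. We prove that a very general Fano
threefold which is not birational to a cubic has a rational zeta function if
and only if it is a rational variety. Furthermore, leaving aside cubic
threefolds, a very general hypersurface of odd dimension at least three has a
rational zeta function if and only if its degree is at most two. The
obstruction is torsion in the topological $K$--theory of a degeneration.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a quasi-projective variety over a field $k$. Kapranov in
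\cite{Kapranov} attaches to $X$ the series
$$\zeta_X(T)=\sum_{n=0}^\infty[\Sym^nX]T^n$$
with coefficients in the Grothendieck ring of varieties $\Knull(\Var_k)$. For
curves he proves rationality and a functional equation, and he asks what
happens in higher dimension. The functional equation involves the inverse of
$\LL=[\A^1]$, so the natural ring of coefficients is
$\cM_k=\Knull(\Var_k)[\LL^{-1}]$. Rationality over $\cM_k$ was conjectured by
Denef and Loeser in \cite{DenefLoeser}.

Larsen and Lunts in \cite{LL1} and \cite{LL2} show that the zeta function of a
smooth projective complex surface is rational over $\Knull(\Var_\C)$ if and
only if the Kodaira dimension is negative. Shein in \cite{Shein} extends their
irrationality statement to higher dimensional varieties with nonnegative
Kodaira dimension or with a holomorphic form of positive even degree, and
\cite{Brauer} treats some unirational varieties by means of unramified
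cohomology. These arguments take place modulo $\LL$, hence say nothing about
$\cM_k$. In \cite{LL3}, Larsen and Lunts use Galois representations modulo
$\ell$ to find a K3 surface whose zeta function is irrational over $\cM_\Q$.

With values in Chow motives with rational coefficients, the picture is
different. Finite dimensional motives have rational zeta functions (see Chapter
13 of \cite{Andre}), and Heinloth in \cite{Heinloth} proves the functional
equation for abelian varieties. The motive of a complex Fano threefold is a sum
of powers of $\LL$ and of a twist of the $h^1$ of an abelian variety
\cite{GG}. So Fano threefolds behave like curves in this setting, and they are
natural candidates for a positive answer to Kapranov's question.

\medskip

In this paper, we decide the question for the very general member of $101$ of
the $105$ families of Fano threefolds.

\begin{thm}[Proposition \ref{threefolds} and Theorem \ref{fano}]\label{mainfano}
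Let $X$ be a very general member of a deformation family of smooth complex Fano
threefolds, and suppose that $X$ is not birational to a smooth cubic threefold.
Then $\zeta_X(T)$ is rational over $\cM_\C$ if and only if $X$ is a rational
variety. In this case
$$\zeta_X\Big(\frac{1}{\LL^3T}\Big)=\LL^{\frac{3e}{2}}T^e\zeta_X(T),$$
where $e$ is the Euler characteristic of $X$.
\end{thm}

This parallels the theorem of Hassett and Tschinkel in \cite{HT} on stable
rationality. It does not follow from it, as stable birational types are lost
when $\LL$ is inverted. Our method also works in every odd dimension, with no
lower bound on the degree in terms of the dimension.

\begin{thm}[Theorem \ref{hyper}]\label{mainhyper}
Let $X\subset\PP^{n+1}_\C$ be a very general hypersurface of degree $d$ and odd
dimension $n\ge3$, where $(d,n)\neq(3,3)$. Then $\zeta_X(T)$ is rational over
$\cM_\C$ if and only if $d\le2$.
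\end{thm}

For example, the zeta function of a very general cubic fivefold is irrational
over $\cM_\C$, and a fortiori over $\Knull(\Var_\C)$. Both results rest on the
following criterion.

\begin{thm}[Theorem \ref{torsion}]
Let $Y$ be a smooth projective complex variety. If $\zeta_Y(T)$ is rational
over $\cM_\C$, then the topological $K$--theory of $Y$ is torsion free.
\end{thm}

The reason is that $p$--torsion in $K^*(Y)$ produces torsion of unbounded order
in the groups $K^*_{S_n}(Y^n)$, which a rational function cannot accommodate.
The varieties in Theorems \ref{mainfano} and \ref{mainhyper} have no such
torsion. We reach them by degenerating to the threefold of Artin and Mumford,
as Voisin does in \cite{Voisin} for stable rationality. Like Nicaise and
Shinder in \cite{NS}, we use the motivic volume for this; in Section
\ref{degenerations} we check that it respects symmetric powers in the cases we
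need. Torsion in cohomology was used to define invariants of $\cM_k$ by Ekedahl
in \cite{Ekedahl}.

Let us state what is not proved here. Cubic threefolds remain open, and so does
the rationality conjecture for Chow motives with rational coefficients. We also
do not exhibit a single homomorphism from $\cM_\C$ to a field under which
$\zeta_X$ becomes irrational. We show that its images in fields cannot all be
rational functions of bounded degree.

\section{Series of bounded degree}
\label{bounded}
Let $k$ be an algebraically closed field of characteristic zero. The zeta
function extends to a group homomorphism
$$\cM_k\longrightarrow 1+T\cM_k[[T]],\quad x\mapsto\zeta_x(T),$$
which satisfies $\zeta_{\LL x}(T)=\zeta_x(\LL T)$ (see \cite{Goettsche}, Lemma
4.4).

Let $A$ be a commutative ring. A series $f\in1+TA[[T]]$ is \emph{rational} if
$f=P/Q$ with $P,Q\in1+TA[T]$. We say that $f$ has \emph{bounded degree} if
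there is an integer $N$ such that, under every homomorphism from $A$ to a
field, $f$ becomes a quotient of two polynomials of degree at most $N$. This is
a uniform version of the pointwise rationality of \cite{LL2}. Rational series
have bounded degree. The series of bounded degree form a subgroup of
$1+TA[[T]]$, and they are preserved by ring homomorphisms.

We call $x\in\cM_k$ \emph{tame} if $\zeta_x$ has bounded degree, and
\emph{wild} otherwise. A variety is called tame or wild if its class is. The
zeta function of a wild variety is irrational. The tame classes form a
$\Z[\LL,\LL^{-1}]$--submodule of $\cM_k$ containing $1$, and tameness is
preserved by isomorphisms of the ground field.

\section{Curves and rational threefolds}
For a smooth projective connected complex curve $C$ of genus $g$, Kapranov
shows that $(1-T)(1-\LL T)\zeta_C(T)$ is a polynomial and that
$$\zeta_C\Big(\frac1{\LL T}\Big)=\LL^{1-g}T^{2-2g}\zeta_C(T).$$
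In particular, $C$ is tame. We call a variety \emph{nodal} if all its
singularities are ordinary double points. Smooth varieties count as nodal.

\begin{prop}\label{threefolds}
Two birational nodal projective complex threefolds are both tame or both wild.
If $X$ is a smooth projective rational threefold with Euler characteristic $e$,
then $\zeta_X$ is rational and
$\zeta_X(\frac1{\LL^3T})=\LL^{\frac{3e}{2}}T^e\zeta_X(T)$.
\end{prop}

\begin{proof}
Blowing up a node adds $\LL^2+2\LL$ to the class of a threefold. By weak
factorization \cite{AKMW}, the classes of two birational smooth projective
threefolds differ by an integral combination of $\LL+\LL^2$ and of classes
$\LL[C]$, where $C$ is a smooth projective curve. This proves the first
statement. It also shows that $[X]$ is an integral combination of $1+\LL^3$,
$\LL+\LL^2$ and classes $\LL[C]$. Their zeta functions are rational and satisfy
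the stated equation with $e=2$, $e=2$ and $e=2-2g$, respectively.
\end{proof}

\section{Torsion in topological $K$--theory}
\label{ktheory}
In this section, all varieties are complex, and $K^*=K^0\oplus K^1$ denotes
topological $K$--theory. We prove

\begin{thm}\label{torsion}
A smooth projective variety $Y$ such that $K^*(Y)$ has torsion is wild.
\end{thm}

\subsection{A sequence of measures}
Fix a prime $p$. For a finitely generated abelian group $G$ and
$1\le r\le\infty$, put
$$b_r(G)=\operatorname{rank}G+2\cdot\#\{\text{summands }\Z/p^a
\text{ with }a\ge r\},$$
where we count in a decomposition of $G$ into indecomposable cyclic groups.
Thus $b_\infty$ is the rank.

\begin{lem}
There are ring homomorphisms $\beta_r:\cM_\C\longrightarrow\Z$ such that
$\beta_r(Y)=b_r(K^*(Y))$ for $Y$ smooth and projective. For each
$x\in\cM_\C$, we have $\beta_r(x)=\beta_\infty(x)$ for $r\gg0$.
\end{lem}

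\begin{proof}
Blowing up a smooth center $Z$ of codimension $c$ adds $c-1$ copies of $K^*(Z)$
to $K^*(Y)$, and the $K$--theory of the exceptional divisor consists of $c$
such copies. Hence Bittner's presentation \cite{Bittner} of $\Knull(\Var_\C)$
by blow--up relations gives an additive map $\beta_r$.

The function spectrum $\KU^Y$ is a finite sum of shifts of $\KU$ and of modules
$\KU/m$, where $m$ is a prime power, and
$\KU^{Y\times Y'}\simeq\KU^Y\wedge_{\KU}\KU^{Y'}$. Multiplication by $m$ is
zero on the $\KU$--module $\KU/m$. Therefore
$$\KU/p^a\wedge_{\KU}\KU/p^b\simeq\KU/p^a\vee\Sigma\KU/p^a
\quad\text{for }a\le b,$$
and $\beta_r$ is multiplicative. As $\beta_r(\LL)=1$, it extends to $\cM_\C$.
The last statement holds for smooth projective varieties, hence for all $x$.
\end{proof}

\subsection{Symmetric powers}
The next formula is the numerical form of a theorem of Bergh, Gorchinskiy,
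Larsen and Lunts in \cite{BGLL}, conjectured by Galkin and Shinder in
\cite{GS}. We include a proof along their lines, to make sure that only
finitely generated groups occur.

\begin{prop}\label{product}
For $Y$ smooth and projective and $1\le r\le\infty$,
$$\sum_{n\ge0}b_r\big(K^*_{S_n}(Y^n)\big)T^n
=\prod_{j\ge1}\beta_r\big(\zeta_Y(T^j)\big).$$
\end{prop}

\begin{proof}
Blanc's topological $K$--theory of dg categories \cite{Blanc} turns
semiorthogonal decompositions into direct sums. On $\Perf([Z/G])$, where a
finite group $G$ acts on a smooth projective variety $Z$, it gives $K_G^*(Z)$
(see \cite{HLP}). For any smooth proper Deligne--Mumford stack $\cX$, the
category $\Perf(\cX)$ is a semiorthogonal component of the derived category of
a smooth projective variety \cite{BLS}. So its topological $K$--theory is
finitely generated, and applying $b_r$ we get an integer $\kappa(\cX)$.

By \cite{Bergh}, the Grothendieck group of Deligne--Mumford stacks is generated
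by the smooth proper ones, subject to the blow--up relations for blow--ups in
smooth centers and for root constructions along smooth divisors. The
semiorthogonal decompositions for these two operations show that $\kappa$
satisfies the relations. Hence $\kappa$ extends to an additive invariant of
Deligne--Mumford stacks. On varieties it equals $\beta_r$.

Now stratify $[Y^n/S_n]$ by the numbers $m_i$ of points of multiplicity $i$.
The stratum for $m=(m_i)$ is $[U_m/H\rtimes\Gamma]$, where
$U_m\subset\prod Y^{m_i}$ is the space of tuples of distinct points,
$H=\prod S_i^{m_i}$ acts trivially and $\Gamma=\prod S_{m_i}$ acts freely. The
irreducible representations of $H$ are tensor products, and $\Gamma$ permutes
the factors, so they form an $H\rtimes\Gamma$--equivariant vector bundle on the
finite set $\Irr H$. Decomposing into isotypic components, we get
$$\Perf([Z/H\rtimes\Gamma])\simeq\Perf([(Z\times\Irr H)/\Gamma])$$
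for every smooth projective $\Gamma$--variety $Z$. These generate the
Grothendieck group of $\Gamma$--varieties, and therefore
$$\kappa([U_m/H\rtimes\Gamma])=\beta_r\big((U_m\times\Irr H)/\Gamma\big).$$
The variety on the right parametrizes finite subsets of $Y$ whose points are
labelled by nonempty partitions, $m_i$ of them of size $i$. Recording at each
point the number of parts equal to $j$, we see that these varieties stratify
the disjoint union of the $\prod_j\Sym^{a_j}Y$ with $\sum ja_j=n$.
\end{proof}

\subsection{Power operations}
For $x\in K^0(Y)$, let $x^{\boxtimes n}\in K^0_{S_n}(Y^n)$ be Atiyah's external
power \cite{Atiyah}. It is multiplicative in $x$. Its image in the $K$--theory
of the Borel construction is the power operation given by the
$E_\infty$--structure of $\KU$ (see \cite{BMMS}, Chapter VIII). For any CW
complex $Y$, write $DY=(Y^p)_{hC_p}$, where $C_p$ is the cyclic group, and let
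$P:K^0(Y)\longrightarrow K^0(DY)$ be the corresponding operation.

The following lemma is a form of the Pontryagin power. For $K$--theory, such
operations were studied by McClure in Chapter IX of \cite{BMMS}.

\begin{lem}\label{pontryagin}
Let $q>1$ be a power of $p$. Suppose that $x\in K^0(Y)$ and $y\in K_0(Y;\Z/q)$
satisfy $\langle x,y\rangle=1$ in $\Z/q$. Then there is
$y'\in K_0(DY;\Z/pq)$ such that $\langle P(x),y'\rangle=1$ in $\Z/pq$.
\end{lem}

\begin{proof}
Let $M=S^1\cup_qe^2$ be the Moore space, and let $u\in\widetilde K^0(M)=\Z/q$
be the pullback of the Bott class under $M\longrightarrow S^2$. By
Spanier--Whitehead duality and Bott periodicity, $y$ is a map of $\KU$--modules
$\KU\wedge M\longrightarrow\KU\wedge Y_+$ along which $x$ pulls back to $u$.
Apply the functor $N\mapsto(N^{\wedge_{\KU}p})_{hC_p}$. We obtain a map
$$\KU\wedge E\longrightarrow\KU\wedge(DY)_+,
\qquad E=(M^{\wedge p})_{hC_p},$$
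along which $P(x)$ pulls back to $P(u)$. So it suffices to find a class in
$\widetilde K_0(E;\Z/pq)$ on which $P(u)$ takes the value $1$.

The reduced cellular chain complex of $E$ is $W\otimes_{C_p}B^{\otimes p}$.
Here $W$ is a free resolution of $\Z$ with $W_0=\Z[C_p]w$, and $B$ has
generators $s$ and $e$ of degrees $1$ and $2$ with $\partial e=qs$. Put
$c=s\otimes e^{\otimes(p-1)}$. Then
$\partial(e^{\otimes p})=q\sum_{g\in C_p}gc$, and $\partial c$ is divisible by
$q$. Choose $v\in W_1$ with $\partial v=\sum_g gw-pw$. The chain
$$z=w\otimes e^{\otimes p}-q\,v\otimes c$$
has degree $2p$ and satisfies
$\partial z=pq\,w\otimes c+q\,v\otimes\partial c$. Hence it is a cycle modulo
$pq$.

Consider the Atiyah--Hirzebruch spectral sequence for
$\widetilde K_*(E;\Z/pq)$. By the Adams splitting of $p$--local $K$--theory,
$d_i=0$ for $2\le i<2p-1$. The later differentials on $z$ land in homological
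degree at most $1$, while $E$ has no reduced homology in degrees less than $p$.
So $z$ lifts to a $K$--homology class $y'$ on the $2p$--skeleton of $E$.

The class $P(u)$ is pulled back from $((S^2)^{\wedge p})_{hC_p}$. The
$2p$--skeleton of this space is $S^{2p}$, and there the class in question is
the $p$--th power of the Bott class. The coefficient of
$w\otimes e^{\otimes p}$ in $z$ is $1$, so $y'$ maps to the fundamental class
of $S^{2p}$. Therefore $\langle P(u),y'\rangle=1$.
\end{proof}

\begin{prop}\label{growth}
Let $Y$ be smooth and projective, and suppose that $K^*(Y)$ has $p$--torsion.
For $n=p^i$, the group $K^0_{S_n}(Y^n)$ contains an element of finite order
divisible by $p^{i+1}$.
\end{prop}

\begin{proof}
By Poincar\'e duality and universal coefficients, $K^0(Y)$ and $K^1(Y)$ have
isomorphic torsion subgroups. So some $x\in K^0(Y)$ generates a direct summand
$\Z/q$, where $q>1$ is a power of $p$. The projection
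$\KU^Y\longrightarrow\KU/q$ onto the corresponding summand is a class
$y\in K_0(Y;\Z/q)$ with $\langle x,y\rangle=1$.

The space $D^iY$ is the Borel construction of $Y^n$ for the subgroup
$C_p\wr\dots\wr C_p$ of $S_n$, and $x^{\boxtimes n}$ restricts to the $i$--fold
iterate of $P$ on $x$. Applying Lemma \ref{pontryagin} $i$ times, we get a
homomorphism $K^0_{S_n}(Y^n)\longrightarrow\Z/p^iq$ sending $x^{\boxtimes n}$
to $1$.

It remains to see that $x^{\boxtimes n}$ has finite order. By multiplicativity,
$$0=(qx)^{\boxtimes n}=[(\C^q)^{\otimes n}]\cdot x^{\boxtimes n}.$$
The character of the $S_n$--representation $(\C^q)^{\otimes n}$ vanishes
nowhere, so its class divides a nonzero integer in the representation ring.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torsion}]
Choose $p$ such that $K^*(Y)$ has $p$--torsion. By Propositions \ref{product}
and \ref{growth}, $\beta_r(\zeta_Y)\ne\beta_\infty(\zeta_Y)$ for every finite
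$r$. Suppose that all these series are quotients of polynomials in $\Q[T]$ of
degree at most $N$. For $r\gg0$, the series $\beta_r(\zeta_Y)$ and
$\beta_\infty(\zeta_Y)$ agree modulo $T^{2N+1}$. Hence they are equal, a
contradiction.
\end{proof}

Artin and Mumford in \cite{AM} construct a quartic surface with exactly ten
nodes such that the double cover $X_{AM}$ of $\PP^3$ branched along it has the
following property: its blow--up $Y$ at the ten nodes is unirational, and
$H^3(Y,\Z)$ has $2$--torsion.

\begin{cor}\label{artinmumford}
The nodal threefold $X_{AM}$ is wild.
\end{cor}

\begin{proof}
As $Y$ is simply connected, $H^1(Y,\Z)=H^5(Y,\Z)=0$. The differentials
$H^0\to H^3\to H^6$ of the Atiyah--Hirzebruch spectral sequence vanish, so
$K^1(Y)=H^3(Y,\Z)$. Now apply Theorem \ref{torsion} and Proposition
\ref{threefolds}.
\end{proof}

\section{Nodal degenerations}
\label{degenerations}

\subsection{The motivic volume}
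Let $K=\bigcup_e\C((t^{1/e}))$ be the field of Puiseux series, with absolute
value $|\cdot|$, valuation ring $R$ and maximal ideal $\fm$. All $R$--schemes
are quasi-projective and of finite presentation. A set of $K$--points of a
variety is \emph{semi-algebraic} if on affine charts it is a finite Boolean
combination of sets $\{|f|\le|g|\}$. Let $\Knull(\VF)$ be the Grothendieck ring
of semi-algebraic sets up to semi-algebraic bijection. It receives a ring
homomorphism from $\Knull(\Var_K)$, given by $[X]\mapsto[X(K)]$.

We use the following consequence of the work of Hrushovski and Kazhdan
\cite{HK} (see \cite{NPS}, Section 2). There is a ring homomorphism
$$\Vol:\Knull(\VF)\longrightarrow\Knull(\Var_\C)$$
such that $\Vol[\cX(R)]=[\cX_\C]$ for every smooth $R$--scheme $\cX$ with
special fiber $\cX_\C$. In particular, $\Vol[K]=\Vol[R]=\LL$ and $\Vol[\fm]=1$,
and $\Vol$ induces a ring homomorphism $\cM_K\longrightarrow\cM_\C$.

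For $S\subseteq X(K)$ semi-algebraic, $\Sym^nS\subseteq(\Sym^nX)(K)$ is
semi-algebraic by quantifier elimination. This construction respects
semi-algebraic bijections, and $\Sym^n(S\sqcup S')$ is the disjoint union of
the $\Sym^iS\times\Sym^{n-i}S'$. So we get a group homomorphism
$x\mapsto\zeta_x$ from $\Knull(\VF)$ to $1+T\Knull(\VF)[[T]]$, which is
compatible with the zeta function on $\Knull(\Var_K)$.

For an $R$--scheme $\cX$ and a locally closed $W\subseteq\cX_\C$, the
\emph{tube} $\tube{W}{\cX}$ is the set of points of $\cX(R)$ which reduce into
$W$. By Hensel's lemma, an \'etale morphism of $R$--schemes which maps $W$
isomorphically onto $W'$ induces a semi-algebraic bijection between their
tubes. If $\cX=V\otimes_\C R$ for a complex variety $V$, we write
$\tube{W}{V}$. A class in $\Knull(\VF)$ is called \emph{constant} if it is an
integral combination of classes of tubes $\tube{W}{V}$. For example, the
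classes of $V(R)$ and of $R^a\times\fm^b$ are constant.

\begin{lem}\label{tubes}
\begin{enumerate}
\item If $\cX$ is smooth along an open subset $U$ of $\cX_\C$, then
$\tube{U}{\cX}$ and $U(R)$ have the same class.
\item If $x$ is constant, then $\Vol(\zeta_x)=\zeta_{\Vol(x)}$.
\item If $x\in\Knull(\Var_K)$ is tame and its image in $\Knull(\VF)$ is
constant, then $\Vol(x)$ is tame.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Locally on $U$, choose an \'etale map to $\A^d$ and lift it to $\cX$. The
fiber product of $\cX$ and $U\otimes R$ over $\A^d_R$ is \'etale over both
factors, and its special fiber contains the diagonal copy of $U$. This
identifies the two tubes piecewise.

(2) We first show that $\tube{W}{V}$ has volume $[W]$. Suppose that $V$ is
smooth. After stratifying $W$ and shrinking $V$, we may assume that $W$ is cut
out by $c$ members of a system of \'etale coordinates on $V$. The argument for
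(1), applied to $V$ and $W\times\A^c$, identifies the tube with
$W(R)\times\fm^c$, which has volume $[W]$.

In general, take a resolution $\pi:V'\longrightarrow V$ which is an isomorphism
outside a nowhere dense closed subset $Z$. Put $Z'=\pi^{-1}Z$ and
$W'=\pi^{-1}W$. As $\pi$ is proper, it induces a bijection
$$\tube{W'}{V'}\setminus\tube{W'\cap Z'}{Z'}\longrightarrow
\tube{W}{V}\setminus\tube{W\cap Z}{Z},$$
and the claim follows by induction on $\dim V$.

Since $V^n\longrightarrow\Sym^nV$ is finite and surjective, the $n$--th
symmetric power of $\tube{W}{V}$ is $\tube{\Sym^nW}{\Sym^nV}$. Its volume is
$[\Sym^nW]$. This proves (2) for tubes, hence for all constant classes.

(3) This follows from (2), because ring homomorphisms preserve bounded degree.
\end{proof}

\subsection{Nodes}

\begin{prop}\label{nodes}
Let $\cX$ be a flat $R$--scheme whose special fiber is nodal of pure dimension
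$2m-1$. Then $[\cX(R)]$ is constant, and
$\Vol[\cX(R)]=[\cX_\C]-\delta\LL^m$ for some integer $\delta\ge0$. The generic
fiber is nodal at all points of $\cX(R)$.
\end{prop}

\begin{proof}
Lemma \ref{tubes}(1) takes care of the tube of the smooth locus. At a node,
$\cX$ is \'etale locally isomorphic to
$$x_1y_1+\dots+x_my_m=\tau$$
for some $\tau\in\fm$ (see \cite{SGA7}, Expos\'e XV, 1.3.2). This gives the
last statement. If $\tau=0$, the tube of the node is constant of volume $1$.

Let $\tau\neq0$. A solution with $x,y\in\fm^m$ has $\max|x_j|>|\tau|$.
Conversely, let $x\in\fm^m\setminus(\tau R)^m$, and let $i$ be the first index
with $|x_i|$ maximal. Then the $y_j\in\fm$ for $j\ne i$ can be chosen freely,
and they determine $y_i\in\fm$. So the tube of the node has the constant class
$([\fm]^m-[R]^m)[\fm]^{m-1}$, whose volume is $1-\LL^m$.
\end{proof}

\begin{cor}\label{verygeneral}
Let $\cX\longrightarrow S$ be a flat projective family of odd relative
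dimension over an irreducible complex variety. If one fiber is nodal and wild,
then the very general fiber is nodal and wild.
\end{cor}

\begin{proof}
Being nodal is an open condition. Let $X_0$ be the given fiber. Choose a
countable algebraically closed field $k\subset\C$ over which the family is
defined, and let $s\ne0$ be a point of $S$ which lies in no proper closed
subset defined over $k$.

Join $0$ and $s$ by an irreducible curve. A branch of this curve at $0$ gives a
morphism $\operatorname{Spec}R\longrightarrow S$. The generic point of this
morphism and the point $s$ yield embeddings of $k(S)$ into $K$ and into $\C$.
Both fields are algebraically closed with the cardinality of the continuum, so
the embeddings correspond under some isomorphism $\C\cong K$. It identifies
$X_s$ with $\cX_K$. By properness, $\cX_K(K)=\cX_R(R)$. If $X_s$ were tame,
then $X_0$ would be tame by Proposition \ref{nodes} and Lemma \ref{tubes}(3).
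\end{proof}

\section{Fano threefolds}
Of the $105$ families of smooth complex Fano threefolds, $88$ consist of
rational varieties, and four consist of varieties birational to smooth cubics
(see the tables in Chapter 12 of \cite{IP}, and \cite{HT}). The other thirteen
are listed below. Hence Theorem \ref{mainfano} follows from Proposition
\ref{threefolds} and

\begin{thm}\label{fano}
The very general member of each of the following families is wild:
\begin{enumerate}
\item double covers of $\PP^3$ branched along a quartic;
\item double covers of the blow--up of $\PP^3$ at a point, branched along an
anticanonical divisor;
\item divisors of bidegree $(2,2)$ in $\PP^2\times\PP^2$;
\item sections of $\Gr(2,5)$ by two hyperplanes and a quadric;
\item intersections of three quadrics in $\PP^6$;
\item double covers of $(\PP^1)^3$ branched along a divisor of degree
$(2,2,2)$;
\item intersections of a quadric and a cubic in $\PP^5$;
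\item quartics in $\PP^4$;
\item double covers of $\PP^3$ branched along a sextic;
\item double covers of $\PP^1\times\PP^2$ branched along a divisor of degree
$(2,4)$;
\item sextics in $\PP(1,1,1,2,3)$;
\item blow--ups of members of \textup{(1)} along the intersection of two
divisors in $|-\frac12K|$;
\item blow--ups of members of \textup{(11)} along the intersection of two
divisors in $|-\frac12K|$.
\end{enumerate}
\end{thm}

\begin{proof}
By Corollary \ref{verygeneral} and Proposition \ref{threefolds}, it is enough
to find in each family a nodal degeneration which is birational to a wild nodal
threefold. The birational maps we use are classical.

\emph{Double solids with nodes.} The singular locus of the Artin--Mumford
quartic is cut out by cubics, so a plane contains at most nine of its ten
nodes. We may therefore choose coordinates $u_0,\dots,u_3$ such that the four
coordinate points are nodes. For $0\le r\le4$, let $\cD_r$ be the family of
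double solids $y^2=f(u)$, where $f$ is a quartic which is singular at the first
$r$ coordinate points. It is irreducible and contains $X_{AM}$. By Corollaries
\ref{artinmumford} and \ref{verygeneral}, its very general member is nodal and
wild. The case $r=0$ is (1).

The quadratic monomials other than $u_0^2,\dots,u_{r-1}^2$ map $\PP^3$
birationally onto a threefold $V_r\subset\PP^{9-r}$. The quartics $f$ above are
exactly the quadratic forms in these monomials. So the very general member of
$\cD_r$ is birational to the double cover $X_r$ of $V_r$ branched along a very
general quadric section. We regard $X_r$ as a quadric section of the cone over
$V_r$. The threefolds $V_r$ are as follows.
\begin{itemize}
\item $V_1$ is the blow--up of $\PP^3$ at a point.
\item $V_2$ is the hyperplane section $\{x_2y_3=x_3y_2\}$ of
$\PP^2\times\PP^2$, via $x=(u_0:u_2:u_3)$ and $y=(u_1:u_2:u_3)$.
\item $V_3$ has coordinates $z=u_3^2$, $a_i=u_iu_3$ and $b_i=u_ju_l$, where
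$\{i,j,l\}=\{0,1,2\}$, and equations
$$zb_i=a_ja_l,\qquad a_0b_0=a_1b_1=a_2b_2.$$
These are the Pl\"ucker relations on a linear section of $\Gr(2,5)$ of
codimension three. In the standard chart, it consists of the matrices
$\left(\begin{smallmatrix}a_0&0&a_2\\0&a_1&a_2\end{smallmatrix}\right)$.
\item $V_4$ is given by $x_{01}x_{23}=x_{02}x_{13}=x_{03}x_{12}$, where
$x_{ij}=u_iu_j$.
\end{itemize}
In the coordinate charts one sees that $V_1,\dots,V_4$ are nodal with $0$, $1$,
$3$ and $6$ nodes. By Bertini's theorem, $X_r$ is nodal with twice as many
nodes, and it is wild.

The threefolds $X_1$ and $X_4$ settle (2) and (5). The cones over
$\PP^2\times\PP^2$ and $\Gr(2,5)$ are Cohen--Macaulay. So their three
dimensional sections by a quadric and by one, respectively three, hyperplanes
form irreducible flat families. These contain $X_2$ and $X_3$, and their
general members are of type (3) and (4).

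In the affine coordinates $u_i/u_3$, the quartics defining $\cD_3$ are exactly
the forms of degree $(2,2,2)$ on $(\PP^1)^3$ which are singular at
$(\infty,\infty,\infty)$. The general one has a node there and no other
singularity. This gives (6).

\emph{Projections.} We use the following case of Bertini's theorem. Let
$a,b,c,d$ be general sections of globally generated line bundles of compatible
degrees. On a smooth fourfold, the divisor $ad=bc$ is nodal, with nodes at
$a=b=c=d=0$. Over a smooth threefold, the double cover $y^2=b^2-ac$ is nodal.
Below, the letters $\ell,q,c,f$ denote forms of degree $1,2,3,4$ which do not
involve $x_0$.

Placing a node of $X_4$ at $(1:0:\dots:0)$, we can write its equations as
$$x_0\ell_1+q_1=x_0\ell_2+q_2=q_3=0.$$
Hence the very general threefold of this shape is nodal and wild. Eliminating
$x_0$, we see that it is birational to
$\{q_3=0,\ \ell_1q_2=\ell_2q_1\}\subset\PP^5$, which is nodal with eight nodes
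and lies on a smooth quadric. This gives (7).

At one of these nodes, the equations can be written as $x_0\ell+q=x_0q'+c=0$.
Again the very general threefold of this shape is nodal and wild. It is
birational to the quartic $\ell c=qq'$, which is nodal with twelve nodes. This
gives (8).

In the same way, the very general quartic $x_0^2q+2x_0c+f=0$ is nodal and wild.
It is birational to the nodal double solid $y^2=c^2-qf$. This gives (9).

Write a very general member of (3) as $Ax_0^2+2Bx_0+C=0$, where $x_0$ is a
coordinate on the first factor. Then $A,B,C$ are general forms of degrees
$(0,2)$, $(1,2)$, $(2,2)$ on $\PP^1\times\PP^2$, and the threefold is
birational to the nodal double cover $y^2=B^2-AC$. This gives (10).

\emph{The remaining families.} For general ternary forms $f_i$ of degree $i$,
consider the sextic
$$y^2=z^3+z^2f_2+zf_4+f_3^2$$
in $\PP(1,1,1,2,3)$. It misses the singular points of the ambient space, and it
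is smooth at the point where the three variables of weight one vanish. Varying
$f_4$ shows that it is smooth at all other points with $z\ne0$. Along $z=0$ its
singular points are given by $f_3=f_4=0$, and they are nodes. The substitution
$y=f_3+zw$ shows that it is birational to the quartic double solid
$$(2z+f_2-w^2)^2=(w^2-f_2)^2+8f_3w-4f_4.$$
Up to a linear change of coordinates, the right hand side is a general quartic.
So (11) follows from (1). Finally, (12) and (13) follow from (1) and (11) by
Proposition \ref{threefolds}.
\end{proof}

\section{Hypersurfaces}
Hyperplanes and smooth quadrics have classes in $\Z[\LL]$, hence rational zeta
functions. So Theorem \ref{mainhyper} follows from

\begin{thm}\label{hyper}
Let $n\ge3$ be odd and $d\ge3$, where $(d,n)\ne(3,3)$. Then the very general
hypersurface of degree $d$ in $\PP^{n+1}_\C$ is wild.
\end{thm}

We will compare two deformations of one singular hypersurface. They are built
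from the following pair of double solids.

\begin{lem}\label{pair}
There are polynomials $F=F_4+g$ and $F'=F_4+g'$ in $\C[u_1,u_2,u_3]$, with
$\deg g,\deg g'\le3$, such that
\begin{enumerate}
\item $F_4=-(q_1^2+q_2^2+q_3^2)$ for quadratic forms $q_i$, and $F_4$ defines a
smooth plane quartic;
\item the projective double solids $D$ and $D'$ defined by $F$ and $F'$ are
nodal, $D$ is wild, and $D'$ is tame.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F$ be the equation of the Artin--Mumford quartic, with a general plane at
infinity. Then $D=X_{AM}$, and $F_4$ is smooth. Every smooth plane quartic is
the determinant of a symmetric $2\times2$ matrix of quadratic forms (see
\cite{Dolgachev}, Section 6.2), which gives (1).

Let $Q_i$ be general quadratic polynomials with leading forms $q_i$, and put
$F'=-(Q_1^2+Q_2^2+Q_3^2)$. Then $D'$ is nodal over $\A^3$ by Bertini's theorem,
and smooth at infinity because $F_4$ is smooth. After a linear change of the
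$Q_i$, we have $F'=Q_1^2-Q_2Q_3$. So $D'$ is birational to
$Q_2s^2+2Q_1s+Q_3=0$, a family of quadric surfaces over the $s$--line. By
Tsen's theorem it is rational, hence tame.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hyper}]
Write $n=2m+3$. We use affine coordinates
$x=(u_1,u_2,u_3,y_1,\dots,y_{2m+1})$ on $\PP^{n+1}$, and we give the $u_i$
weight $1$ and the $y_j$ weight $2$. Put
$$h=\begin{cases}
F_4+\sum_jy_j^2&\text{if }d\ge4,\\
2(y_1q_1+y_2q_2+y_3q_3)+\sum_jy_j^2&\text{if }d=3.
\end{cases}$$
The second line makes sense because $m\ge1$ for $d=3$. In the coordinates
$y_j+q_j$ for $j\le3$, it turns into the first. In both cases, $h$ has degree
at most $d$, is weighted homogeneous of weight $4$, and has the origin as its
only critical point.

Let $f$ be the sum of $h$ and a general linear combination of the monomials of
degree at most $d$ and weight greater than $4$. Let $X_*$ be the hypersurface
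obtained by homogenizing $f$ to degree $d$. We claim that $X_*$ is smooth away
from the origin. By Bertini's theorem, we only have to consider common zeros of
the added monomials. For $d\ge5$, the origin is the only one. For $d\le4$, they
lie in the linear space $\{y=0\}$. If $d=4$, then $X_*$ meets this space in the
cone $F_4=0$, which is smooth away from the origin. If $d=3$, the derivatives
with respect to $y_1,y_2,y_3$ along this space are $2q_1,2q_2,2q_3$. As $F_4$
is smooth, they vanish simultaneously only at the origin. This proves the
claim.

Let $X,X'\subset\PP^{n+1}_K$ be the hypersurfaces of degree $d$ given by
$$f+t^4g(u/t)\quad\text{and}\quad f+t^4g'(u/t).$$
Both equations define flat $R$--schemes with special fiber $X_*$. Put
$\|x\|=\max(|u_i|,|y_j|^{1/2})$, and write
$\lambda\cdot x=(\lambda u,\lambda^2y)$. We cut $X(K)$ and $X'(K)$ into three
parts.

The first part is the tube of the complement of the origin in $X_*$. Here $X$
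and $X'$ are smooth, and the two classes agree by Lemma \ref{tubes}(1).

The second part is given by $|t|<\|x\|<1$. Write such a point of $X$ as
$\lambda\cdot\xi$ with $|\lambda|=\|x\|$, so that $\xi\in R^{n+1}$ has nonzero
reduction $\bar\xi$. In the variable $\xi$, after division by $\lambda^4$, both
equations have coefficients in $R$ and reduce to $h$. Let $i$ be the first
index such that $\partial_ih(\bar\xi)\ne0$. By Hensel's lemma, there is a
unique point of $X'$ obtained by changing $\xi_i$ by an element of $\fm$. This
construction does not depend on $\lambda$. It is semi-algebraic, preserves
$\|x\|$ and $i$, and can be reversed. So again $X$ and $X'$ are smooth here,
and the two classes agree.

The third part is given by $\|x\|\le|t|$. Substituting $x=t\cdot\xi$ and
dividing by $t^4$, we identify it with the set of $R$--points of a flat affine
hypersurface over $R$. The special fibers are
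$$U=\{h+g=0\}\cong\Big\{F+\sum y_j^2=0\Big\},\qquad
U'=\{h+g'=0\}\cong\Big\{F'+\sum y_j^2=0\Big\},$$
which are nodal of odd dimension $n$.

By Proposition \ref{nodes}, $X$ and $X'$ are nodal, the image of $[X]-[X']$ in
$\Knull(\VF)$ is constant, and
$$\Vol([X]-[X'])\equiv[U]-[U']\mod\Z[\LL].$$
For a polynomial $\varphi$ in $l$ variables and two further variables $a,b$, we
have $[\{ab=\varphi\}]=(\LL-1)\LL^l+\LL[\{\varphi=0\}]$. Apply this $m$ times.
Since $D$ and $D'$ have the same part at infinity, we get
$$[U]-[U']=\LL^m([D]-[D']).$$
This class is wild by Lemma \ref{pair}. By Lemma \ref{tubes}(3), one of $X$ and
$X'$ is wild. Transporting it along an isomorphism of fields $K\cong\C$, we
obtain a wild nodal hypersurface of degree $d$ in $\PP^{n+1}_\C$. Corollary
\ref{verygeneral} concludes the proof.
\end{proof}

\begin{rem}
Every homomorphism used above is a composition of field isomorphisms, volumes
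and some $\beta_r$, so it sends $\LL$ to $1$. Hence our arguments do not apply
once $\LL-1$ is inverted as well.
\end{rem}

\end{document}
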